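\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step} #1.}

\title{Scaling limits for the self-repelling\\ fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the long-time behavior of a $d$-dimensional fractional Brownian motion with Hurst parameter $H$ which is penalized for coming close to itself. If $H<\frac12$, $Hd>2$ and the repulsion is weak, we prove that the rescaled path converges to the fractional Brownian motion, with unchanged variance. The proof combines a dyadic decomposition of the self-interaction with convexity estimates and needs no Markov property. If $H>\frac12$, we prove that in every dimension and for every strength of the repulsion the path stretches along a straight line, to a length of order $T^{2(1+H)/3}$, and we identify its limiting profile. The second result shows that the Flory-type formula proposed for this model fails in every dimension $d\ge2$.
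\end{abstract}

\section{Introduction}

Let $B$ be a fractional Brownian motion in $\R^d$ with Hurst parameter $H\in(0,1)$, and consider the polymer measure
\begin{equation}\label{model}
dQ_T=\frac1{Z_T}\,e^{-\beta L_T}\,dP,\qquad L_T=\int_0^T\!\!\int_0^Tw(B_t-B_s)\,ds\,dt .
\end{equation}
Here $\beta>0$, $Z_T$ is the normalizing constant, and $w\ge0$ is a continuous radial function with compact support such that $w(0)>0$. When $w$ is the convolution of the indicator of the unit ball with itself, this is the model studied by Chen, Kuzgun, Mueller and Xia \cite{CKMX}. It is a finite range version of the fractional Edwards model of \cite{GOSS}. The basic problem is to find the exponent $\nu$ for which $|B_T|$, or the radius of gyration
\[
R_T=\Bigl(\frac1{2T^2}\int_0^T\!\!\int_0^T|B_t-B_s|^2\,ds\,dt\Bigr)^{1/2},
\]
is of order $T^\nu$ under $Q_T$. Adapting Flory's argument, Bornales, Oliveira and Streit \cite{BOS} proposed
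\begin{equation}\label{flory}
\nu=\frac{2+2H}{d+2}\quad\text{if }Hd<2,\qquad\quad\nu=H\quad\text{if }Hd\ge2 .
\end{equation}
This was proved in \cite{CKMX} for $d=1$. For $d\ge2$ the upper and lower bounds of that paper do not match, and to our knowledge the exponent was not known for any $H\ne\frac12$.

We shall find the scaling limit of the whole path in two ranges of the parameters. If $H<\frac12$, $Hd>2$ and $\beta$ is small, then under $Q_T$, as $T\to\infty$,
\begin{equation}\label{res1}
\{T^{-H}B_{Ts}\}_{0\le s\le1}\ \Longrightarrow\ \{B_s\}_{0\le s\le1},
\end{equation}
where the limit is the free fractional Brownian motion. If $H>\frac12$, then for all $d\ge1$ and all $\beta>0$,
\begin{equation}\label{res2}
\{T^{-2(1+H)/3}B_{Ts}\}_{0\le s\le1}\ \Longrightarrow\ \Bigl\{(\beta c_w)^{1/3}\,\Theta\int_0^sp(t)\,dt\Bigr\}_{0\le s\le1}.
\end{equation}
In this formula $\Theta$ is uniformly distributed on the unit sphere, $c_w$ is the integral of $w$ along a line through the origin, and $p$ is the positive solution of
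\begin{equation}\label{eqp}
p(s)=H(2H-1)\int_0^1|s-t|^{2H-2}\,p(t)^{-2}\,dt,\qquad 0\le s\le1 .
\end{equation}
Thus (\ref{flory}) is correct in the first range. When $H>\frac12$ it is wrong for the model (\ref{model}) in every dimension $d\ge2$, on both sides of the line $Hd=2$.

Our starting point for (\ref{res1}) is the treatment of the stochastic Feynman--Kac functional by Hu, Nualart and Song \cite{HNS}. Given the path, that functional is Gaussian, and its variance is a double time integral of the same type as $L_T$. Indeed, if $w$ is the covariance of a centered stationary Gaussian field $\zeta$, then $e^{-\beta L_T}$ is the average over $\zeta$ of $\exp(i\sqrt{2\beta}\int_0^T\zeta(B_t)\,dt)$. Following Le Gall \cite{LG}, the authors of \cite{HNS} cut the double integral into dyadic cells, use scaling to see that the cells are small, and add one generation of cells at a time. We apply this scheme at large scales. A cell of side $r$, at distance $r$ from the diagonal, contributes on average at most a constant times
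\begin{equation}\label{delta}
\delta(r)=\beta\min(r^2,r^{2-Hd}),
\end{equation}
which is summable over all dyadic $r$ exactly when $Hd>2$.

The new difficulty is that the cells are not independent, and that the partition function is exponentially small in $T$, so that H\"older's inequality cannot be used to separate them. In Section \ref{sec2} we write $B$ as a superposition of independent modes with finite range. In Section \ref{sec3} we integrate out the modes and the cells together, from small scales to large ones, and we prove that the resulting effective potential has a small second derivative, uniformly in the remaining modes. This is the main estimate of the paper. The limit (\ref{res1}) is deduced from it in Section \ref{sec4}.

The case $H>\frac12$ is treated in Section \ref{sec5} by a different and simpler argument. Adding a velocity $v$ to the path costs about $v^2T^{2-2H}$, which is now much smaller than $T$, and it reduces $L_T$ to about $T/v$ in any dimension. We turn this competition into a variational problem and solve it. Some auxiliary lemmas are collected in the Appendix.

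We end this introduction by comparing our results with earlier work. For $H=\frac12$ and $d\ge5$, the lattice analogue of (\ref{res1}) is the theorem of Brydges and Spencer \cite{BS}, extended to the strictly self-avoiding walk by Hara and Slade \cite{HS}. Their lace expansion relies on the independence of the steps, and the interaction changes the variance of the limit. That the variance does not change in (\ref{res1}) is analogous to the absence of field renormalization in long-range spin models \cite{FMN}. In dimension one, (\ref{res2}) sharpens the order of magnitude found in \cite{CKMX} to a limit theorem.

Several of our tools come from other contexts. Finite range decompositions are standard in renormalization group arguments (see \cite{BGM}). Estimating the Hessian of an effective potential after a partial integration is an idea from the theory of gradient fields (see \cite{BY,CDM}). Bounding return probabilities by deleting part of a repulsive interaction and bootstrapping is familiar from the construction of the three-dimensional polymer measure \cite{Bol}.

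Our results do not cover large $\beta$ in (\ref{res1}), the case $H=\frac12$, or the range $H<\frac12$, $Hd\le2$. For $d\ge2$, the exponent in this last range remains open.

\section{Preliminaries}\label{sec2}

Fix a smooth even function $k\ge0$, supported in $(-1,1)$, positive on $[-\frac12,\frac12]$ and with integral one, and set $k_r(x)=r^{-1}k(x/r)$. A point $(x,r)$ of $\M=\R\times(0,\infty)$ will be called a \emph{mode} with center $x$ and radius $r$. It \emph{covers} $t$ if $|t-x|<r$. Define
\[
e_t(x,r)=c_H\,r^{H-1}\Bigl[k\Bigl(\frac{t-x}r\Bigr)-k\Bigl(\frac{-x}r\Bigr)\Bigr].
\]
By translation and scaling, the squared norm of $e_t-e_s$ in $L^2(\M)$ is a finite multiple of $|t-s|^{2H}$, and we choose $c_H$ so that the multiple is one. Let $W$ be an $\R^d$-valued white noise on $\M$. For a Borel set $A\subset\M$ and $u\in L^2(\M)=L^2(\M;\R^d)$ we put
\[
B^A_t=\int_Ae_t\,dW,\qquad Ku(t)=\int_\M e_t\,u\,dx\,dr,\qquad W(u)=\int_\M u\cdot dW ,
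\]
and we write $|u|$ for the norm of $u$. The processes $B^A$ have continuous versions, and $B=B^\M$ is a two-sided fractional Brownian motion. An increment $B^A_t-B^A_s$ involves only the modes which cover $s$ or $t$. We shall often use the Cameron--Martin formula
\begin{equation}\label{CM}
E\,G(W+u)=E\bigl[G(W)\exp\bigl(W(u)-\tfrac12|u|^2\bigr)\bigr].
\end{equation}
We refer to \cite{Bog} for this and other standard facts about Gaussian measures.

By a \emph{potential} we mean a bounded real function $F$ on $C(\R;\R^d)$ which depends only on the restriction of its argument to a compact interval and is continuous for uniform convergence there. By a \emph{form} we mean a nonnegative quadratic form $S$ on a linear subspace of $C(\R;\R^d)$, extended by $+\infty$. We say that $F$ is \emph{controlled by} $S$ if
\begin{equation}\label{control}
|F(\varphi+h)+F(\varphi-h)-2F(\varphi)|\le S(h)\qquad\text{for all }\varphi,h .
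\end{equation}
Equivalently, on every affine space $\varphi+\{S<\infty\}$, the function $h\mapsto F(\varphi+h)+\frac12S(h)$ is convex and $h\mapsto F(\varphi+h)-\frac12S(h)$ is concave. If $F$ is also even, then
\begin{equation}\label{even}
|F(h)-F(0)|\le\tfrac12S(h).
\end{equation}

The letters $C$ and $c$ stand for positive constants whose values may change. In Sections \ref{sec3} and \ref{sec4} they depend only on $H$, $d$ and $w$, and ``$\beta$ small'' means that $\beta$ is below a constant of this kind.

\section{Definition and regularity of the effective potential}\label{sec3}

In this section we assume that $H<\frac12$ and $Hd>2$. We fix $T\ge1$ and $r_*>0$. No constant will depend on these two numbers.

\begin{definition}
A \emph{profile} is a bounded function $\rho\colon\R\to[0,\infty)$ with Lipschitz constant at most $\frac1{100}$. We set $N_\rho=\{(x,r):r\le\rho(x)\}$. A pair $s<t$ is called a \emph{bond}, of length $t-s$. A \emph{coupling} is a measurable function $g(s,t)$ with values in $[0,2\beta]$ which vanishes unless $0\le s<t\le T$ and $t-s\ge r_*$. The pair $(\rho,g)$ is \emph{admissible} if $g(s,t)=0$ whenever $t-s>\rho(s)$.
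\end{definition}

For a coupling $g$ and a profile $\rho$, we define the effective potential
\[
F_{\rho,g}(\varphi)=-\log E\exp\bigl(-L_g(\varphi+B^{N_\rho})\bigr),\qquad L_g(f)=\iint g(s,t)\,w(f(t)-f(s))\,ds\,dt .
\]
It is an even potential. We denote by $\mu^\varphi_{\rho,g}$ the law of $X=\varphi+B^{N_\rho}$ under the probability whose density is proportional to $e^{-L_g(X)}$. The same notation is used for $\rho\equiv\infty$, with $N_\infty=\M$.

Let $\theta$ be the absolute constant of Lemma \ref{twoconst}, and put
\[
a=\min\Bigl(\frac{\theta(Hd-2)}8,\frac\theta4,\frac{1-2H}2\Bigr),\qquad b=\frac\theta{16},\qquad\eta(r)=\beta^b\min(r,r^{-1})^a .
\]
Then $\eta(r)r^{(1-2H)/2}$ is nondecreasing, $\eta(r)r^{-1/2}$ is nonincreasing, and by (\ref{delta}),
\begin{equation}\label{deta}
\delta(r)^{\theta/8}\le\beta^b\eta(r).
\end{equation}
For a continuous function $h$ which is locally in the Sobolev space $W^{2,2}$ on $\{\rho>0\}$, we set
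\[
[h]_\rho=\rho^{1-2H}|h'|^2+\rho^{3-2H}|h''|^2,\qquad q_\rho(h)=\int_{\{\rho>0\}}\eta(\rho)\,[h]_\rho\,dx .
\]
For other functions $h$, all forms built from $[h]_\rho$ are taken to be infinite.

\begin{theorem}\label{main}
Suppose that $H<\frac12$ and $Hd>2$. There exists $\beta_0=\beta_0(H,d,w)>0$ such that, for $\beta\le\beta_0$ and every admissible pair $(\rho,g)$, the potential $F_{\rho,g}$ is controlled by $q_\rho$.
\end{theorem}

For $m\in\Z$, let $(\mathrm H_m)$ be the conclusion of the theorem for the profiles with $\sup\rho\le2^m$. The proof is an induction on $m$ and rests on two propositions. The first one bounds the probability of a self-contact.

\begin{proposition}\label{pin}
Suppose that $\beta$ is small and $(\mathrm H_m)$ holds. Let $\rho$ be a profile or $\rho\equiv\infty$, and let $(\rho\wedge2^m,g)$ be admissible. If $0<t-s\le\rho(s)$, then, for every $\varphi$ and every $y\in\R^d$,
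\begin{align}
\int w(X_t-X_s)\,d\mu^\varphi_{\rho,g}&\le C\min\bigl(1,(t-s)^{-Hd}\bigr),\label{pin1}\\
\int e^{y\cdot(X_t-X_s)}\,d\mu^0_{\rho,g}&\le C\exp\bigl(|y|^2(t-s)^{2H}\bigr).\label{pin2}
\end{align}
\end{proposition}

\begin{proof}
\step1 We first delete the bonds which are close to $s$ or $t$ in comparison with their length. Set
\[
\rho^\circ(x)=\min\Bigl(\rho(x),2^m,\frac{\dist(x,\{s,t\})}{100}\Bigr),\qquad g^\circ(s',t')=g(s',t')\one_{\{t'-s'\le\rho^\circ(s')\}},
\]
and $A=N_\rho\setminus N_{\rho^\circ}$. No mode of $N_{\rho^\circ}$ covers $s$ or $t$. Hence $e=\one_{N_\rho}(e_t-e_s)$ is supported in $A$, and $X_t-X_s=\varphi(t)-\varphi(s)+\int e\,dW$. The modes with $\frac14(t-s)\le r\le\frac12(t-s)$ and $|x-s|\le r/2$ belong to $N_\rho$ and do not cover $t$. Therefore the norm $\sigma$ of $e$ satisfies
\[
c(t-s)^H\le\sigma\le(t-s)^H .
\]

Under the probability with density proportional to $e^{-L_{g^\circ}(X)}$, the restriction of $W$ to $A$ has density proportional to $\exp(-F_{\rho^\circ,g^\circ}(\varphi+B^A))$. By $(\mathrm H_m)$, the potential $F_{\rho^\circ,g^\circ}$ is controlled by $q_{\rho^\circ}$. By Lemma \ref{forms}, $q_{\rho^\circ}(Ku)\le C\beta^b|u|^2\le\frac14|u|^2$ for $u\in L^2(A)$. Condition on the part of $W|_A$ which is orthogonal to $e$. The vector $\sigma^{-1}\int e\,dW$ then has a density $n$ such that
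\[
n(y_0+y)\,n(y_0-y)\ge n(y_0)^2e^{-2|y|^2}\qquad\text{for all }y_0,y\in\R^d .
\]
So $\frac12(n(y_0+y)+n(y_0-y))\ge n(y_0)e^{-|y|^2}$, and integration in $y$ gives $n(y_0)\le C$. Since $w$ is bounded and integrable, (\ref{pin1}) holds for $g^\circ$, with a constant $M_0$.

By Lemma \ref{conv}, $F_{\rho,g^\circ}$ is controlled by $2q_{\rho^\circ}$. Thus, by (\ref{CM}) and (\ref{even}),
\[
\int e^{y\cdot(X_t-X_s)}\,d\mu^0_{\rho,g^\circ}=\exp\Bigl(\tfrac12|y|^2\sigma^2+F_{\rho,g^\circ}(0)-F_{\rho,g^\circ}(K(ye))\Bigr)\le e^{|y|^2\sigma^2}.
\]

\step2 For $0\le\lambda\le1$, let $M(\lambda)$ be the best constant in (\ref{pin1}) over all $\rho,g,\varphi,s,t$ as in the statement with $g\le2\beta\lambda$. Then $M(0)\le M_0$. Since $0\le L_g\le T^2\|w\|_\infty\sup g$, we also have
\[
M(\lambda)\le M(\lambda')\le M(\lambda)\exp\bigl(2\beta(\lambda'-\lambda)T^2\|w\|_\infty\bigr)\qquad\text{for }\lambda\le\lambda'.
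\]
Hence $M$ is finite and continuous.

Let $g\le2\beta\lambda$. A bond of length $r$ deleted in Step 1 starts within distance $100r$ of $\{s,t\}$. Because $Hd>2$,
\[
\int L_{g-g^\circ}\,d\mu^\varphi_{\rho,g^\circ}\le2\beta M(\lambda)\int_0^\infty400\,r\min(1,r^{-Hd})\,dr\le C\beta M(\lambda).
\]
Jensen's inequality now gives
\begin{equation}\label{dom}
\mu^\varphi_{\rho,g}\le e^{C\beta M(\lambda)}\mu^\varphi_{\rho,g^\circ},
\end{equation}
and so $M(\lambda)\le M_0e^{C\beta M(\lambda)}$. For $\beta$ small, this excludes the value $M(\lambda)=2M_0$. By continuity, $M(1)<2M_0$, which is (\ref{pin1}). Finally, (\ref{pin2}) follows from (\ref{dom}) and Step 1.
\end{proof}

The second proposition measures the effect of adding one generation of bonds.

\begin{proposition}\label{scale}
Suppose that $\beta$ is small and $(\mathrm H_{m-1})$ holds. Let $\ell=2^m$, let $(\rho,g)$ be admissible with $\sup\rho\le\ell$, and set $g^-=g\one_{\{t-s\le\ell/2\}}$. Then $F_{\rho,g}-F_{\rho,g^-}$ is controlled by the form
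\begin{equation}\label{Sm}
h\mapsto C_1\beta^b\eta(\ell)\int\frac\rho\ell\,[h]_\rho\,dx ,
\end{equation}
where $C_1$ depends only on $H$, $d$ and $w$.
\end{proposition}

\begin{proof}
We write both partition functions as weak perturbations of a system of independent blocks and compare their cluster expansions.

\step1 No mode of $N_\rho$ covers a zero of $\rho$, and no bond of $g$ crosses one. Both potentials are therefore sums over the connected components of $\{\rho>0\}$, and we may assume that this set is an interval. The map $x\mapsto x+10\rho(x)$ is an increasing bijection of this interval, which is thus a union of blocks
\[
J_i=[x_i,x_{i+1}],\qquad x_{i+1}=x_i+10\rho(x_i),\qquad i\in\Z .
\]
On $J_i$ we have $0.9\rho(x_i)\le\rho\le1.1\rho(x_i)$. A mode of $N_\rho$ which covers a point of $J_i$ has its center in $J_{i-1}\cup J_i\cup J_{i+1}$. A bond of $g$ which starts in $J_i$ ends in $J_i\cup J_{i+1}$. Only finitely many blocks contain the starting point of such a bond.

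Let $\rho_i(x)=\frac1{100}\dist(x,\R\setminus J_i)$ and $g_i=g\one_{\{t-s\le\rho_i(s)\}}$, and put $\rho'=\sum_i\rho_i$ and $g'=\sum_ig_i$. Then $\rho'$ is a profile, $\rho'\le\rho\wedge(\ell/2)$ and $g'\le g^-$. Write
\[
F_i=F_{\rho_i,g_i},\qquad q_i=q_{\rho_i},\qquad A=N_\rho\setminus N_{\rho'},\qquad\psi=B^A .
\]
By $(\mathrm H_{m-1})$, $F_i$ is controlled by $q_i$. Lemma \ref{forms} gives, for $u\in L^2(A)$,
\begin{equation}\label{trace}
\sum_iq_i(Ku)\le C\beta^b|u|^2,\qquad Eq_i(\psi)\le C\int_{J_i}\frac{\eta(\rho_i)}{\rho_i}\,dx\le C\int_0^\infty\frac{\eta(r)}r\,dr\le C\beta^b .
\end{equation}

\step2 Fix $\varphi$, and fix $h$ for which (\ref{Sm}) is finite. Put $\|h\|_i^2=\int_{J_i}[h]_\rho\,dx$ and note that $q_i(h)\le\beta^b\|h\|_i^2$. By (\ref{trace}), the function
\[
u\mapsto\tfrac12|u|^2+\sum_iF_i(\varphi+Ku)
\]
is continuous, convex and coercive on $L^2(A)$. Let $u_*$ be a minimizer, and set $\varphi_*=\varphi+Ku_*$. Let $\lambda_i$ be the derivative of $F_i$ at $\varphi_*$ given by Lemma \ref{deriv}. There is $v_i\in L^2(A)$ with $\lambda_i(Ku)=\langle v_i,u\rangle$ for $u\in L^2(A)$. Since $Eq_i(\psi)<\infty$ and $\lambda_i$ is continuous for $q_i$, we have $\lambda_i(\psi)=W(v_i)$ almost surely. Minimality means that $u_*=-\sum_iv_i$.

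For real $\tau$, set $X=\varphi_*+\tau h+B^{N_\rho}$ and
\begin{align*}
\chi_i&=\exp\bigl(-L_{g_i}(X)+F_i(\varphi_*)+\lambda_i(\tau h+\psi)\bigr),\\
\cR_i&=F_i(\varphi_*+\tau h+\psi)-F_i(\varphi_*)-\lambda_i(\tau h+\psi).
\end{align*}
Given $W|_A$, the variables $\chi_i$ are independent, with means $e^{-\cR_i}$. Define $V_i,V_i^+\in[0,1]$ by
\[
1-V_i=\exp\bigl(-L_{(g^--g')\one_{\{s\in J_i\}}}(X)\bigr),\qquad1-V_i^+=\exp\bigl(-L_{(g-g^-)\one_{\{s\in J_i\}}}(X)\bigr),
\]
and put $\xi_i=\chi_i(1-V_i)(1-V_i^+)-1$. Shifting $W$ by $u_*$ and using (\ref{CM}), we obtain
\begin{equation}\label{repr}
\exp\bigl(-F_{\rho,g}(\varphi+\tau h)\bigr)=\exp\Bigl(-\tfrac12|u_*|^2-\sum_i\bigl(F_i(\varphi_*)+\tau\lambda_i(h)\bigr)\Bigr)\,E\prod_i(1+\xi_i).
\end{equation}
The same identity holds for $g^-$, with the same exponential factor, if $V_i^+$ is replaced by zero.

The variable $\xi_i$ depends only on modes with centers in $J_{i-1}\cup\dots\cup J_{i+2}$. Hence groups of factors whose indices are at distance at least $4$ are independent. With the terminology of Lemma \ref{cluster}, it follows that
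\begin{equation}\label{poly}
E\prod_i(1+\xi_i)=\Xi(z(\cdot,\tau)),\qquad z(\gamma,\tau)=E\prod_{i\in\gamma}\xi_i .
\end{equation}
We denote by $z^-(\gamma,\tau)$ the activities which correspond to $g^-$.

\step3 Fix a finite interval $I\subset\Z$ and put $\|h\|_I^2=\sum_{\dist(i,I)\le2}\|h\|_i^2$. In this step and the next, $\tau$ is real, $|\tau|\,\|h\|_I\le2$, and $\dist(i,I)\le1$. By Lemma \ref{deriv}, $|\cR_i|\le4\beta^b+q_i(\psi)$. A nonnegative quadratic form $q$ of a centered Gaussian vector satisfies $E\exp(q/(4Eq))\le2$. Thus (\ref{trace}) yields, for $\beta$ small,
\begin{equation}\label{Rbound}
\|e^{\pm\cR_i}\|_{L^8}\le C,\qquad\|e^{-\cR_i}-1\|_{L^8}\le C\beta^b .
\end{equation}

For $\gamma\subset I$, let $P_\gamma$ be the probability with density $\prod_{j\in\gamma}\chi_je^{\cR_j}$, and let $E_\gamma$ be its expectation. Under $P_\gamma$, the noise $W|_A$ keeps its Gaussian law. Given $W|_A$, the noises $W|_{N_{\rho_j}}$ are independent, and the law of each depends only on the increments of $\psi$ in $J_j$. We claim that
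\begin{equation}\label{Vbound}
E_\gamma V_i\le C\beta^{1/2},\qquad E_\gamma V_i^+\le C\delta(\ell)^{1/2}.
\end{equation}

To prove this we may replace $\gamma$ by $\gamma\cap\{i,i+1\}$. The measure with density $\prod_{j\in\gamma}\chi_j$ then has total mass at most $C$. Its density is proportional to $\exp(-L_{\tilde g}(X)+W(v))$, where $\tilde g=\sum_{j\in\gamma}g_j$ and $v=\sum_{j\in\gamma}v_j$. By (\ref{CM}), after normalization it gives $X$ the law $\mu^{\tilde\varphi}_{\rho,\tilde g}$, with $\tilde\varphi=\varphi_*+\tau h+Kv$. So Proposition \ref{pin} applies, with $m-1$ in place of $m$. A bond of length $r$ which enters $V_i$ starts within distance $100r$ of an endpoint of $J_i$. A bond which enters $V_i^+$ has length between $\ell/2$ and $\ell$, and $|J_i|\le10\ell$. Using $1-e^{-x}\le x$, we find
\[
E_\gamma\Bigl[V_i\prod_{j\in\gamma}e^{-\cR_j}\Bigr]\le C\beta\int_0^\infty r\min(1,r^{-Hd})\,dr\le C\beta,\qquad E_\gamma\Bigl[V_i^+\prod_{j\in\gamma}e^{-\cR_j}\Bigr]\le C\delta(\ell).
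\]
The Cauchy--Schwarz inequality and (\ref{Rbound}) now give (\ref{Vbound}).

\step4 We estimate the activities of a polymer $\gamma\subset I$. If each $f_i$ is a function of $\cR_i$, $V_i$ and $V_i^+$, then the $f_i$ with indices in one class modulo $4$ are independent under any $P_{\gamma'}$. Hence, by H\"older's inequality,
\begin{equation}\label{holder}
E_{\gamma'}\prod_i|f_i|\le\prod_i\|f_i\|_{L^4(P_{\gamma'})}.
\end{equation}

Write $\xi_i=(\chi_i-1)-\chi_i\tilde V_i$, where $0\le\tilde V_i\le V_i+V_i^+$, and expand $\prod_{i\in\gamma}\xi_i$. In a given term, let $\gamma_1$ be the set of indices for which $\chi_i\tilde V_i$ is chosen. Let $\gamma_2$ be the set of $i\in\gamma\setminus\gamma_1$ with $i-1\in\gamma_1$, and let $\gamma_3$ be the rest of $\gamma$. For $i\in\gamma_3$, the noise on $N_{\rho_i}$ enters only the factor $\chi_i-1$, which can therefore be replaced by $e^{-\cR_i}-1$. For $i\in\gamma_2$, we split $\chi_i-1$ into its two terms. In this way $z(\gamma,\tau)$ becomes a sum of at most $4^{|\gamma|}$ terms of the form
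\[
\pm E_{\gamma_1\cup\gamma_2'}\Bigl[\prod_{i\in\gamma_1}e^{-\cR_i}\tilde V_i\prod_{i\in\gamma_2'}e^{-\cR_i}\prod_{i\in\gamma_3}(e^{-\cR_i}-1)\Bigr],\qquad\gamma_2'\subset\gamma_2 .
\]
Since $|\gamma_2|\le|\gamma_1|$, we have $|\gamma_1|+|\gamma_3|\ge|\gamma|/2$. The same expansion applies to $z^-$. From (\ref{Rbound}), (\ref{Vbound}) and (\ref{holder}) we obtain
\begin{equation}\label{zreal}
|z(\gamma,\tau)|+|z^-(\gamma,\tau)|\le(C\beta^c)^{|\gamma|}.
\end{equation}

We also have
\begin{equation}\label{zsum}
z(\gamma,\tau)=\sum_{\gamma'\subset\gamma}(-1)^{|\gamma\setminus\gamma'|}y(\gamma',\tau),\qquad y(\gamma',\tau)=E_{\gamma'}\prod_{i\in\gamma'}e^{-\cR_i}(1-V_i)(1-V_i^+),
\end{equation}
and $0\le y(\gamma',\tau)\le C^{|\gamma|}$ by (\ref{holder}). Replacing $V^+_i$ by zero changes $y(\gamma',\tau)$ by at most
\[
\sum_{j\in\gamma'}E_{\gamma'}\Bigl[V_j^+\prod_{i\in\gamma'}e^{-\cR_i}\Bigr]\le C^{|\gamma|}\delta(\ell)^{1/4}.
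\]
Hence $|z-z^-|\le C^{|\gamma|}\delta(\ell)^{1/4}$. Taking the geometric mean with (\ref{zreal}), we get
\begin{equation}\label{zdiff}
|z(\gamma,\tau)-z^-(\gamma,\tau)|\le\delta(\ell)^{1/8}(C\beta^c)^{|\gamma|}.
\end{equation}

\step5 We extend these bounds to complex $\tau$, moving the dependence on $\tau$ from $w$ to the Gaussian density. Let $J=\bigcup_{i\in I}(J_i\cup J_{i+1})$, and let $r_0$ be the minimum of $\rho$ over the blocks with $\dist(i,I)\le3$. The lengths of these blocks lie between $r_0$ and $C^{|I|}r_0$. Take a point $x_0\in J$, and multiply $h-h(x_0)$ by a smooth cutoff which equals one on $J$, vanishes at distance $r_0$ from $J$, and has $n$th derivative bounded by $Cr_0^{-n}$ for $n\le2$. Applying Lemma \ref{reproduce} to this product, we find $u\in L^2(N_\rho)$ and a constant $C_0\ge1$ such that
\[
Ku-h\text{ is constant on }J,\qquad|u|\le C_0^{|I|}\|h\|_I .
\]

For $\gamma'\subset I$, the definition of $\chi_i$ shows that
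\[
y(\gamma',\tau)=e^{\tau\alpha}E\bigl[G(\varphi_*+\tau h+B^{N_\rho})\,e^{W(v)}\bigr].
\]
Here $\alpha$ is real, $v=\sum_{i\in\gamma'}v_i$, and $G\ge0$ is a bounded function of the increments of its argument on $J$. By (\ref{CM}),
\[
y(\gamma',\tau)=\exp\bigl(\tau(\alpha-\langle u,v\rangle)-\tfrac12\tau^2|u|^2\bigr)\,E\bigl[G(\varphi_*+B^{N_\rho})\,e^{W(v)+\tau W(u)}\bigr].
\]
Thus $y(\gamma',\cdot)$ is an entire function, and
\[
|y(\gamma',\tau)|\le\exp\bigl(\tfrac12(\operatorname{Im}\tau)^2|u|^2\bigr)\,y(\gamma',\operatorname{Re}\tau).
\]

If $\|h\|_I=0$, the activities of the polymers in $I$ do not depend on $\tau$. Otherwise, put $\tau_I=(C_0^{|I|}\|h\|_I)^{-1}$. By (\ref{zsum}) and its analogue for $z^-$, both activities are bounded by $C^{|\gamma|}$ on the disc $|\tau|<2\tau_I$. Lemma \ref{twoconst}, together with (\ref{zreal}) and (\ref{zdiff}), gives for $\gamma\subset I$ and complex $|\tau|\le\tau_I$,
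\begin{equation}\label{zcomplex}
|z^-(\gamma,\tau)|\le(C\beta^c)^{|\gamma|},\qquad|z(\gamma,\tau)-z^-(\gamma,\tau)|\le\delta(\ell)^{\theta/8}(C\beta^c)^{|\gamma|}.
\end{equation}

\step6 We apply Lemma \ref{cluster} with $\epsilon=(2C_0)^{-2}$, and we take $\beta$ so small that $2(C\beta^c)^n\le\vartheta^n$ in (\ref{zcomplex}) for all $n\ge1$. By (\ref{repr}) and (\ref{poly}), for real $\tau$ near zero,
\[
(F_{\rho,g^-}-F_{\rho,g})(\varphi+\tau h)=\sum_I\bigl[U_I(z(\cdot,\tau))-U_I(z^-(\cdot,\tau))\bigr],
\]
and the sum is finite. Let $\cT$ be the set of indices $i$ such that $\rho>\ell/2$ somewhere on $J_i$. Since $V_i^+=0$ for $i\notin\cT$, only the intervals $I$ which meet $\cT$ contribute.

For $|\tau|\le\tau_I$, the function $\omega\mapsto U_I(z^-+\omega(z-z^-))$ is analytic and bounded by $\epsilon^{|I|}$ on the disc $|\omega|\le\delta(\ell)^{-\theta/8}$. By the Schwarz lemma, the term of index $I$ is at most $2\delta(\ell)^{\theta/8}\epsilon^{|I|}$ in modulus. Cauchy's estimate in $\tau$ then gives
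\[
\Bigl|\frac{d^2}{d\tau^2}(F_{\rho,g}-F_{\rho,g^-})(\varphi+\tau h)\Big|_{\tau=0}\Bigr|\le4\delta(\ell)^{\theta/8}\sum_{I\cap\cT\ne\emptyset}4^{-|I|}\|h\|_I^2\le C\delta(\ell)^{\theta/8}\sum_i2^{-\dist(i,\cT)}\|h\|_i^2 .
\]
On $J_i$ we have $\rho\ge c\,\ell\,(0.9)^{\dist(i,\cT)}$. In view of (\ref{deta}), the right-hand side is at most (\ref{Sm}). As $\varphi$ is arbitrary, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given a profile $\rho$, let $S_j$ be the form (\ref{Sm}) for the scale $2^j$ and the profile $\rho\wedge2^j$. For $n\in\{1-2H,3-2H\}$ and $r>0$, the monotonicity properties of $\eta$ give
\[
\sum_{2^j\le r}\eta(2^j)2^{jn}+r^n\sum_{2^j>r}\eta(2^j)\,r2^{-j}\le C\eta(r)r^n .
\]
Hence, for every $m$,
\begin{equation}\label{sumS}
\sum_{j\le m}S_j\le C_2\beta^b\,q_{\rho\wedge2^m}.
\end{equation}
Let $\epsilon_j=C_3\eta(2^j)$, where $C_3$ is the constant in Lemma \ref{forms}(i), and let $\Pi_m=\prod_{j\le m}(1+2\epsilon_j)$. Choose $\beta_0$ so that Proposition \ref{scale} applies, $\sup_m\Pi_m\le2$ and $2C_2\beta_0^b\le1$.

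We show by induction on $m$ that $F_{\rho,g}$ is controlled by $\Pi_m\sum_{j\le m}S_j$ whenever $(\rho,g)$ is admissible and $\sup\rho\le2^m$. By (\ref{sumS}), this implies $(\mathrm H_m)$. If $2^m<r_*$, then $g=0$ and there is nothing to prove.

Assume the assertion for $m-1$, and put $\rho^-=\rho\wedge2^{m-1}$. Then $F_{\rho^-,g^-}$ is controlled by $S=\Pi_{m-1}\sum_{j<m}S_j\le q_{\rho^-}$. The modes in $A=N_\rho\setminus N_{\rho^-}$ have radii in $(2^{m-1},2^m]$, so $S(Ku)\le\epsilon_m|u|^2$ on $L^2(A)$ by Lemma \ref{forms}(i). Lemma \ref{conv} shows that $F_{\rho,g^-}$ is controlled by $(1+2\epsilon_m)S$. By Proposition \ref{scale}, $F_{\rho,g}-F_{\rho,g^-}$ is controlled by $S_m$. Adding these two bounds completes the induction.
\end{proof}

\section{Scaling limit above the critical dimension}\label{sec4}

We can now prove (\ref{res1}).

\begin{theorem}\label{gauss}
Suppose that $H<\frac12$, $Hd>2$ and $\beta\le\beta_0$. Under $Q_T$, the process $Y^T_s=T^{-H}B_{Ts}$, $0\le s\le1$, converges in law in $C([0,1];\R^d)$, as $T\to\infty$, to a standard fractional Brownian motion with Hurst parameter $H$. Moreover, for $0\le s<t\le T$ and $y\in\R^d$,
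\begin{equation}\label{subgauss}
E_{Q_T}\exp\bigl(y\cdot(B_t-B_s)\bigr)\le C\exp\bigl(|y|^2(t-s)^{2H}\bigr).
\end{equation}
\end{theorem}

\begin{proof}
Let $g=2\beta$ on $\{0\le s<t\le T,\ t-s\ge r_*\}$. As $r_*\downarrow0$, $L_g(B)$ converges boundedly to $\beta L_T$. So (\ref{subgauss}) follows from Theorem \ref{main} and (\ref{pin2}), with $\rho\equiv\infty$ and $2^m\ge T$. By Kolmogorov's criterion, the laws of $Y^T$ are tight.

The pair formed by the constant profile $T$ and the coupling $g$ is admissible. By Theorem \ref{main} and Lemmas \ref{conv} and \ref{forms}, the potential $F_{\infty,g}$ is controlled by $2q_T$. Letting $r_*\downarrow0$, we see that the same is true of
\[
F(\varphi)=-\log E\exp\Bigl(-\beta\int_0^T\!\!\int_0^Tw\bigl(B_t-B_s+\varphi(t)-\varphi(s)\bigr)\,ds\,dt\Bigr).
\]

Let $\zeta\in C_c^\infty((0,1);\R^d)$ and $G=-\int_0^1\zeta'(s)\cdot Y^T_s\,ds$. Under $P$, the variable $G$ is Gaussian, with a variance $\sigma^2$ which does not depend on $T$. The function $h(t)=E(B_tG)$ equals $T^Hf(t/T)$, where $f$ does not depend on $T$ and $f'$ has Fourier transform $c|\xi|^{1-2H}\hat\zeta(\xi)$. In particular $f',f''\in L^2(\R)$, and
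\[
q_T(h)=\beta^bT^{-a}\int_\R\bigl(|f'|^2+|f''|^2\bigr)\,dx .
\]
By (\ref{CM}) and (\ref{even}),
\[
\bigl|\log E_{Q_T}e^G-\tfrac12\sigma^2\bigr|=|F(h)-F(0)|\le q_T(h)\longrightarrow0 .
\]
This holds for every $\zeta$. These linear functionals determine the law of a continuous process starting at zero, so every limit point is the fractional Brownian motion.
\end{proof}

Since (\ref{subgauss}) provides uniform integrability, we also obtain the convergence of moments.

\begin{corollary}
Under the assumptions of Theorem \ref{gauss},
\[
\lim_{T\to\infty}T^{-2H}E_{Q_T}|B_T|^2=d,\qquad\lim_{T\to\infty}T^{-2H}E_{Q_T}R_T^2=\frac d{(2H+1)(2H+2)} .
\]
\end{corollary}

\begin{remark}
The condition $Hd>2$ makes the total weight of the bonds which cross a given time finite. The condition $H<\frac12$ enters through (\ref{sumS}). The bonds of length $r\le T$ contribute about $\eta(r)(r/T)^{1-2H}$ to the second derivative of $F$ at the scale $T$. For $H>\frac12$ this quantity grows with $T$, and we show next that the behavior is then completely different.
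\end{remark}

\section{The case $H>\frac12$}\label{sec5}

In this section $H>\frac12$, while $d\ge1$ and $\beta>0$ are arbitrary.

\subsection{Preliminaries}

Let $\cH$ be the Cameron--Martin space of $\{B_s\}_{0\le s\le1}$, with norm $\|\cdot\|$, and let
\[
\Gamma\zeta(s)=H(2H-1)\int_0^1|s-t|^{2H-2}\zeta(t)\,dt .
\]
For a bounded function $\zeta$ supported in $[0,1]$, the variance of $\int\zeta\cdot dB$ is
\[
\langle\zeta,\Gamma\zeta\rangle=c\int_\R|\xi|^{1-2H}|\hat\zeta(\xi)|^2\,d\xi\le C\|\zeta\|_{L^2}^2 .
\]
It follows that every $f\in\cH$ is absolutely continuous, with $f'\in L^2$ and
\begin{equation}\label{dual}
\int_0^1\zeta\cdot f'\,ds\le\|f\|\,\langle\zeta,\Gamma\zeta\rangle^{1/2}.
\end{equation}
Bounded sets of $\cH$ are relatively compact in $C([0,1];\R^d)$. The norm, extended by $+\infty$, is lower semicontinuous there. We write $D_\varepsilon f(s)=\varepsilon^{-1}(f(s+\varepsilon)-f(s))$.

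\begin{lemma}\label{deriveps}
For $f\in\cH$ and $0<\varepsilon<1$,
\begin{equation}\label{Deps}
\int_0^{1-\varepsilon}|D_\varepsilon f-f'|\,ds\le C\varepsilon^{H-1/2}\|f\| .
\end{equation}
If $f_n\to f$ uniformly, $\sup_n\|f_n\|<\infty$ and $\varepsilon_n\to0$, then $f_n'$ and $D_{\varepsilon_n}f_n$ converge to $f'$ in measure.
\end{lemma}

\begin{proof}
Let $j=\varepsilon^{-1}\one_{[0,\varepsilon]}$, and let $\zeta$ be supported in $[0,1-\varepsilon]$ with $|\zeta|\le1$. Then $\int\zeta\cdot(D_\varepsilon f-f')=\int(j*\zeta-\zeta)\cdot f'$. Since $|\hat j(\xi)-1|^2\le C|\varepsilon\xi|^{2H-1}$, (\ref{Deps}) follows from (\ref{dual}). For fixed $\varepsilon$, $D_\varepsilon f_n\to D_\varepsilon f$ uniformly. Together with (\ref{Deps}), this proves the second assertion.
\end{proof}

\subsection{The variational problem}

Let $c_w=2\int_0^\infty w(\tau\mathbf e)\,d\tau$, where $\mathbf e$ is a unit vector, and set $\kappa=\beta c_w$. Define
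\[
\mathcal J(f)=\frac12\|f\|^2+\kappa\int_0^1\frac{ds}{|f'(s)|}
\]
on $\cH$, and $\mathcal J=\infty$ elsewhere. By Lemma \ref{deriveps} and Fatou's lemma, $\mathcal J$ has compact sublevel sets in $C([0,1];\R^d)$. Let $p$ be a positive continuous solution of (\ref{eqp}), which exists by Lemma \ref{schauder}, and put $f_*(s)=\kappa^{1/3}\int_0^sp(t)\,dt$.

\begin{proposition}\label{var}
The minimizers of $\mathcal J$ are the functions $f_*\mathbf e$ with $|\mathbf e|=1$, and
\[
\min\mathcal J=\frac32\,\kappa^{2/3}\int_0^1\frac{ds}{p(s)} .
\]
In particular, the positive continuous solution of (\ref{eqp}) is unique.
\end{proposition}

\begin{proof}
Set $m=\kappa/(f_*')^2$. By (\ref{eqp}), $\Gamma m=f_*'$. Hence $f_*\mathbf e\in\cH$, and
\[
\|f_*\mathbf e\|^2=\langle m,\Gamma m\rangle=\kappa\int_0^1\frac{ds}{f_*'}=:\mathcal E,\qquad\mathcal J(f_*\mathbf e)=\tfrac32\mathcal E .
\]
Let $\mathcal J(f)<\infty$ and $n=f'/|f'|$. By convexity, $\kappa/|f'|\ge2mf_*'-m|f'|$, with equality only where $|f'|=f_*'$. Applying (\ref{dual}) to $\zeta=mn$, we obtain
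\[
\mathcal J(f)\ge\tfrac12\|f\|^2-\|f\|\,\langle mn,\Gamma(mn)\rangle^{1/2}+2\mathcal E\ge2\mathcal E-\tfrac12\langle mn,\Gamma(mn)\rangle\ge\tfrac32\mathcal E .
\]
The last inequality holds because the kernel of $\Gamma$ is positive, and it is strict unless $n$ is constant almost everywhere. So equality forces $f'=f_*'\mathbf e$ for a fixed unit vector $\mathbf e$.
\end{proof}

\subsection{Scaling limit}

\begin{theorem}\label{rod}
Suppose that $H>\frac12$, and let $\nu=\frac23(1+H)$. Under $Q_T$, the process $Y^T_s=T^{-\nu}B_{Ts}$, $0\le s\le1$, converges in law in $C([0,1];\R^d)$, as $T\to\infty$, to $f_*\Theta$, where $\Theta$ is uniformly distributed on the unit sphere. Moreover,
\[
\lim_{T\to\infty}T^{-(4-2H)/3}\log Z_T=-\min\mathcal J .
\]
\end{theorem}

\begin{proof}
Put $a_T=T^{2\nu-2H}=T^{2-\nu}=T^{(4-2H)/3}$, and note that $\nu>1$. Under $P$, $Y^T$ has the law of $a_T^{-1/2}B$. A change of variables gives $L_T=a_T\Lambda_T(Y^T)$, where
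\[
\Lambda_T(f)=2\int_0^{T^\nu}\!\!\int_0^{1-\tau T^{-\nu}}w\bigl(\tau D_{\tau T^{-\nu}}f(s)\bigr)\,ds\,d\tau .
\]

\step1 Let $f=f_*\mathbf e$. By the Cameron--Martin formula and Jensen's inequality,
\[
a_T^{-1}\log Z_T\ge-\tfrac12\|f\|^2-\beta E\Lambda_T(f+Y^T).
\]
The expectation of the integrand of $\Lambda_T(f+Y^T)$ is
\[
Ew\bigl(\tau D_{\tau T^{-\nu}}f(s)+(\tau T^{1-\nu})^H\mathcal N\bigr),
\]
where $\mathcal N$ is a standard normal vector. It converges to $w(\tau f'(s))$. Since $\min f_*'>0$ and $w$ has compact support, it is bounded for $T\ge1$ by $CP(\tau^H|\mathcal N|\ge c\tau-C)$, which is integrable in $\tau$. By dominated convergence,
\begin{equation}\label{lower}
\liminf_{T\to\infty}a_T^{-1}\log Z_T\ge-\mathcal J(f)=-\min\mathcal J .
\end{equation}

\step2 Let $\mathcal C$ be a closed subset of $C([0,1];\R^d)$ and let $\lambda<\inf_{\mathcal C}\mathcal J$. Define
\[
\Phi_{M,\varepsilon}(f)=2\int_{1/M}^M\int_0^{1-\varepsilon}w(\tau D_\varepsilon f(s))\,ds\,d\tau .
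\]
We claim that there is $M>1$ such that, for all sufficiently small $\varepsilon$,
\begin{equation}\label{approx}
\tfrac12\|f\|^2+\beta\Phi_{M,\varepsilon}(f)\ge\lambda\qquad\text{for all }f\in\mathcal C .
\end{equation}
Otherwise there are $\varepsilon_n\to0$ and $f_n\in\mathcal C$ with $\frac12\|f_n\|^2+\beta\Phi_{n,\varepsilon_n}(f_n)<\lambda$. Along a subsequence, $f_n$ converges uniformly to some $f\in\mathcal C$, and $D_{\varepsilon_n}f_n\to f'$ almost everywhere by Lemma \ref{deriveps}. We have $2\int_0^\infty w(\tau x)\,d\tau=c_w/|x|$, both sides being infinite for $x=0$. Thus Fatou's lemma gives $\mathcal J(f)\le\lambda$, a contradiction.

\step3 Fix $M$ as in Step 2. For $T$ so large that $MT^{-\nu}\le\varepsilon$, consider the seminorm
\[
\mathcal S_T(f)=\int_{1/M}^M\int_0^{1-\varepsilon}|D_{\tau T^{-\nu}}f(s)-D_\varepsilon f(s)|\,ds\,d\tau .
\]
Let $\alpha>0$. Since $w$ is bounded and uniformly continuous, there is $\alpha'>0$, independent of $\varepsilon$ and $T$, such that
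\[
\beta\Lambda_T(f)\ge\beta\Phi_{M,\varepsilon}(f)-\alpha\qquad\text{whenever }\mathcal S_T(f)\le\alpha' .
\]
By (\ref{Deps}), $\mathcal S_T(f)\le CM\varepsilon^{H-1/2}\|f\|$. Moreover,
\[
E\mathcal S_T(Y^T)\le C_Ma_T^{-1/2}T^{\nu(1-H)}=C_MT^{H(1-\nu)}\longrightarrow0 .
\]
The Gaussian concentration inequality therefore gives, for large $T$,
\[
P\bigl(\mathcal S_T(Y^T)>\alpha'\bigr)\le\exp\bigl(-c\,a_T\,\alpha'^2M^{-2}\varepsilon^{1-2H}\bigr).
\]
We fix $\varepsilon$ so small that the right-hand side is at most $e^{-\lambda a_T}$ and (\ref{approx}) holds.

The process $a^{-1/2}B$ satisfies the large deviation principle with speed $a$ and good rate function $\frac12\|f\|^2$ (see \cite{DS}), and $\Phi_{M,\varepsilon}$ is bounded and continuous. By Varadhan's lemma and (\ref{approx}),
\[
\limsup_{T\to\infty}a_T^{-1}\log E\bigl[e^{-\beta L_T};\,Y^T\in\mathcal C\bigr]\le-\lambda+\alpha .
\]
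Hence this upper limit is at most $-\inf_{\mathcal C}\mathcal J$.

\step4 Taking for $\mathcal C$ the whole space and using (\ref{lower}), we obtain the limit of $a_T^{-1}\log Z_T$. Next, let $\mathcal C$ be the complement of an open neighborhood of the set of minimizers. Since $\mathcal J$ has compact sublevel sets, $\inf_{\mathcal C}\mathcal J>\min\mathcal J$, and so $Q_T(Y^T\in\mathcal C)\to0$. Finally, $Q_T$ is invariant under the orthogonal group. Together with Proposition \ref{var}, this identifies the limit law.
\end{proof}

\begin{corollary}
If $H>\frac12$, then in every dimension, in $Q_T$-probability,
\[
T^{-2(1+H)/3}R_T\longrightarrow(\beta c_w)^{1/3}\Bigl(\frac12\int_0^1\!\!\int_0^1\Bigl(\int_s^tp(r)\,dr\Bigr)^2ds\,dt\Bigr)^{1/2}.
\]
In particular, (\ref{flory}) does not hold for the model (\ref{model}) when $d\ge2$.
\end{corollary}

\appendix
\section*{Appendix}
\setcounter{section}{1}
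\setcounter{theorem}{0}
\setcounter{equation}{0}

\begin{lemma}\label{deriv}
Suppose that the potential $F$ is controlled by $S$. For every $\varphi$ there is a linear functional $\lambda$ on $\{S<\infty\}$ such that
\[
|F(\varphi+h)-F(\varphi)-\lambda(h)|\le\tfrac12S(h).
\]
Moreover, $|\lambda(h)|\le2(\|F\|_\infty S(h))^{1/2}$.
\end{lemma}

\begin{proof}
The convex function $F(\varphi+\cdot)+\frac12S$ and the concave function $F(\varphi+\cdot)-\frac12S$ have the same one-sided directional derivative $\lambda$ at zero. It is both sublinear and superlinear, hence linear, and the first inequality follows from convexity and concavity. Applying that inequality to $\tau h$, we get $\tau|\lambda(h)|\le2\|F\|_\infty+\frac12\tau^2S(h)$, and we optimize over $\tau>0$.
\end{proof}

\begin{lemma}\label{conv}
Suppose that the potential $F$ is controlled by $S$, and that $S(Ku)\le\epsilon|u|^2$ for all $u\in L^2(A)$, where $0<\epsilon\le\frac12$. Then $G(\varphi)=-\log E\exp(-F(\varphi+B^A))$ is controlled by $(1+2\epsilon)S$.
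\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality and (\ref{control}), $G(\varphi+h)+G(\varphi-h)-2G(\varphi)\le S(h)$.

For the lower bound, let $(u_n)$ be an orthonormal basis of $L^2(A)$. The series $\sum_nW(u_n)Ku_n$ converges to $B^A$ locally uniformly, almost surely. So it suffices to consider a finite-dimensional space of functions $u$. We have
\[
S(\tau h+Ku)\le\frac{\tau^2S(h)}{1-\epsilon}+\frac{S(Ku)}\epsilon\le(1+2\epsilon)\tau^2S(h)+|u|^2 .
\]
Therefore
\[
(\tau,u)\mapsto F(\varphi+\tau h+Ku)+\tfrac12|u|^2+\tfrac12(1+2\epsilon)\tau^2S(h)
\]
is convex. By Pr\'ekopa's theorem \cite{Pre}, a marginal of a log-concave function is log-concave. Hence $G(\varphi+\tau h)+\frac12(1+2\epsilon)\tau^2S(h)$ is convex in $\tau$.
\end{proof}

\begin{lemma}\label{forms}
In the setting of Section \ref{sec3}, let $\rho$ be a profile and $A\subset\M\setminus N_\rho$.
\begin{itemize}
\item[\rm(i)] If $u\in L^2(A)$ is supported on radii in $(2^{n-1},2^n]$, then $q_\rho(Ku)\le C_3\eta(2^n)|u|^2$.
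\item[\rm(ii)] For every $u\in L^2(A)$, $q_\rho(Ku)\le C\beta^b|u|^2$.
\item[\rm(iii)] On $\{\rho>0\}$, $E[B^A]_\rho\le C/\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
If a mode $(x,r)\in A$ covers $t$, then $\rho(t)\le\rho(x)+r/100<2r$. So in (i) the derivatives of $Ku$ vanish where $\rho>2^{n+1}$. Young's inequality in $x$ and the Cauchy--Schwarz inequality in $r$ give
\[
\|(Ku)'\|_{L^2}^2\le C2^{n(2H-1)}|u|^2,\qquad\|(Ku)''\|_{L^2}^2\le C2^{n(2H-3)}|u|^2 .
\]
Since $\eta(r)r^{1-2H}$ is increasing, (i) follows.

For (ii), write $u=\sum_nu_n$ according to the radius. Then
\[
q_\rho(Ku)^{1/2}\le C\sum_n\eta(2^n)^{1/2}|u_n|\le C\beta^{b/2}|u| .
\]

For (iii), and $j=1,2$, the variance of the $j$th derivative of $B^A$ at $t$ is at most
\[
C\int_{\rho(t)/2}^\infty r^{2H-1-2j}\,dr=C\rho(t)^{2H-2j}.\qedhere
\]
\end{proof}

\begin{lemma}\label{reproduce}
Let $f\in W^{2,2}(\R;\R^d)$ have compact support, and let $r_0>0$. There is $u\in L^2(\M)$, vanishing unless $r\le r_0$ and $\dist(x,\operatorname{supp}f)\le r_0$, such that $Ku=f-f(0)$ and
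\[
|u|^2\le C\bigl(r_0^{-1-2H}\|f\|_{L^2}^2+r_0^{3-2H}\|f''\|_{L^2}^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $\phi$ be smooth, equal to one near zero and to zero on $[1,\infty)$. Then
\[
f=-\int_0^\infty\partial_r\bigl[\phi(r/r_0)\,k_r*k_r*f\bigr]\,dr=\int_0^\infty k_r*v_r\,dr,
\]
where
\[
v_r=-r_0^{-1}\phi'(r/r_0)\,k_r*f-2\phi(r/r_0)\,\partial_r(k_r*f).
\]
Take $u(x,r)=c_H^{-1}r^{-H}v_r(x)$. Since $k$ is even, $\|\partial_r(k_r*f)\|_{L^2}\le Cr\|f''\|_{L^2}$, and the bound follows.
\end{proof}

The next statement is the two-constants theorem for a half-disc (see \cite{Ran}).

\begin{lemma}\label{twoconst}
There is an absolute constant $\theta\in(0,1)$ with the following property. If $f$ is analytic and bounded by $M$ on $\{|\tau|<2\}$, and $|f|\le m\le M$ on $(-2,2)$, then $|f|\le m^\theta M^{1-\theta}$ on $\{|\tau|\le1\}$.
\end{lemma}

A \emph{polymer} is a finite nonempty set $\gamma\subset\Z$ whose consecutive elements differ by at most $3$. Two polymers are \emph{compatible} if their distance is at least $4$. For complex activities $z(\gamma)$, of which finitely many are nonzero, let $\Xi(z)$ be the sum of $\prod_\gamma z(\gamma)$ over all families of pairwise compatible polymers.

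\begin{lemma}\label{cluster}
For every $\epsilon\in(0,1)$ there is $\vartheta>0$ such that, if $|z(\gamma)|\le\vartheta^{|\gamma|}$ for all $\gamma$, then
\[
\Xi(z)=\exp\sum_IU_I(z),\qquad|U_I(z)|\le\epsilon^{|I|}.
\]
The sum runs over the finite intervals of $\Z$ and has finitely many nonzero terms. Each $U_I$ is an analytic function of $(z(\gamma))_{\gamma\subset I}$ which is real for real activities.
\end{lemma}

\begin{proof}
We use the theorem of Koteck\'y and Preiss \cite{KP}. Suppose that, for a function $D\ge0$ and every polymer $\gamma$, the sum of $|z(\gamma')|e^{|\gamma'|+D(\gamma')}$ over the polymers $\gamma'$ incompatible with $\gamma$ is at most $|\gamma|$. The theorem states that $\log\Xi$ is then a sum of terms $\Phi(\mathcal G)$, indexed by the sets $\mathcal G$ of polymers which are connected for the incompatibility relation. Each $\Phi(\mathcal G)$ is analytic in the activities of $\mathcal G$, is real for real activities, and vanishes if one of them does. Moreover, the sum of $|\Phi(\mathcal G)|\exp\sum_{\gamma'\in\mathcal G}D(\gamma')$ over the sets $\mathcal G$ containing a polymer incompatible with $\gamma$ is at most $|\gamma|$.

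At most $7|\gamma|\,n3^{n-1}$ polymers of size $n$ are incompatible with $\gamma$. So the hypothesis holds with $D(\gamma)=3|\gamma|\log(1/\epsilon)$ if $\vartheta$ is small. Let $U_I$ be the sum of $\Phi(\mathcal G)$ over the sets $\mathcal G$ whose union has convex hull $I$. For such a set, $\sum_{\gamma'\in\mathcal G}|\gamma'|\ge|I|/3$. Taking $\gamma=\{\min I\}$ gives the bound.
\end{proof}

\begin{lemma}\label{schauder}
If $H>\frac12$, then (\ref{eqp}) has a positive continuous solution.
\end{lemma}

\begin{proof}
For $0<\varepsilon<1$, the map $p\mapsto\Gamma((p\vee\varepsilon)^{-2})$ is continuous from $C([0,1])$ into a compact subset of this space. By Schauder's theorem it has a fixed point $p\ge0$. Let $m=\int_0^1(p\vee\varepsilon)^{-2}\,ds$. Then $\int_0^1p\,ds\le Cm$, and Jensen's inequality gives $m\ge(Cm+1)^{-2}$. Hence $m\ge c$, with $c>0$ independent of $\varepsilon$. Since $|s-t|^{2H-2}\ge1$, we get $p\ge H(2H-1)c$. For small $\varepsilon$ we thus have $p\vee\varepsilon=p$.
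\end{proof}

\end{document}
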